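# The Lasserre Hierarchy Is Optimal Among Semidefinite Relaxations of the Metric Traveling Salesman Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many semidefinite programs (SDPs) have been proposed as relaxations of the metric traveling salesman problem (TSP), and their integrality gaps have been analyzed one at a time. We show that one explicit hierarchy is as strong as every small SDP. If any SDP relaxation of quasi-polynomial size has integrality gap $\rho$, then polylogarithmically many levels of the Lasserre hierarchy over permutation matrices have gap at most $\rho+\epsilon$. Such a statement was previously known only for symmetric SDPs. The same guarantee holds for the hierarchy applied to the path TSP. This gives a relaxation of the path TSP with gap strictly below $3/2$, which the Held–Karp relaxation cannot achieve.

## 1 Introduction

An instance of the metric TSP consists of $n$ cities with symmetric, nonnegative distances that satisfy the triangle inequality. The goal is to find a shortest tour through all the cities. In the path TSP, the tour is replaced by a path with two prescribed ends. The *integrality gap* of a relaxation is the worst-case ratio between the true optimum and the value of the relaxation.

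The benchmark is the subtour LP. Its gap is at least $4/3$, and Wolsey [24] bounded it by $3/2$. Karlin, Klein, and Oveis Gharan [13] lowered this bound by a small absolute constant. For the path TSP, the corresponding Held–Karp relaxation has gap at least $3/2$ (see [1]).

SDPs are the natural candidates for doing better. Relaxations have been built from algebraic connectivity [9], association schemes [10], and permutation matrices [11, 20]. Gutekunst and Williamson [12] showed that all of these have unbounded gap. They asked for an SDP with finite gap that does not impose the subtour constraints directly, and they asked what SDPs can achieve once those constraints are added. Behind both questions is a broader one: which SDP relaxation of the TSP is the best?

For constraint satisfaction problems, Lee, Raghavendra, and Steurer [16] proved that the Lasserre hierarchy [15] is optimal among all SDPs of polynomial size. Kothari and Lin [14] recently obtained exponential size lower bounds for such problems, and OpenAI [19] obtained them for the matching polytope. For the TSP, optimality has been known only under a symmetry assumption. Braun et al. [5], following Lee, Raghavendra, Steurer, and Tan [17], showed that $O(k)$ levels of the hierarchy match every *symmetric* SDP of size $n^k$.

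Our main result removes that assumption. Let $\mathrm{Las}_k$ denote level $k$ of the Lasserre hierarchy over permutation matrices. It is an explicit SDP of size $n^{O(k)}$, and for $k\ge2$ it strengthens the relaxation of Povh and Rendl [20] studied in [12].

**Theorem 1.1.** *There is a constant $c$, and for each $\epsilon\in(0,1)$ a constant $c_\epsilon$, such that the following holds. Suppose that the metric TSP on $n^{40}$ cities has an SDP relaxation of size $r\ge 2$ with integrality gap at most $\rho$. If*
$$k\ \ge\ c_\epsilon\,(\log n)^{c/\epsilon}\log r,$$
*then $\mathrm{Las}_k$ has integrality gap at most $\rho+\epsilon$ on $n$ cities, both for the metric TSP and for the metric path TSP.*

The competing SDP is arbitrary. It may contain the subtour constraints, and it need not be symmetric or efficiently constructible. Three consequences follow.

- A quasi-polynomial-size SDP improves on the gap of the subtour LP by a constant if and only if a polylogarithmic level of the hierarchy does.
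- A gap for $n^{\Omega(1)}$ levels of the hierarchy holds, up to $\epsilon$, for all SDPs of size below $2^{n^{\Omega(1)}}$.
- A polylogarithmic level has gap below $3/2$ for the path TSP. Traub, Vygen, and Zenklusen [23] reduced the path TSP to the TSP algorithmically, but we know of no earlier instance-independent relaxation of this size with such a gap.

The theorem identifies the best relaxation, but it does not compute the best gap. In particular, we do not decide whether SDPs beat the subtour LP for tours.

The proof has two parts. The first compares an arbitrary SDP with the hierarchy when the tour is broken into loops through a depot. It follows the planting strategy of [16]. Its smoothing step takes square roots of Gram matrices one coordinate at a time. To our recollection this device also underlies [19], and we do not claim it; we prove the version we need from scratch. The second part converts a Lasserre solution for an arbitrary metric into such loops. It borrows hierarchical decomposition from [2, 22], the separation of dense regions from [4], region growing from [18], and randomly opened facilities from [8].

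Section 2 gives the definitions. Section 3 treats instances with a depot, where a constant level already suffices. Section 4 proves Theorem 1.1, and Section 5 lists open questions.

## 2 SDP Relaxations of the TSP

### 2.1 Notation and Preliminaries

Let $V$ be the set of $n$ cities. As in [12], a metric may put distinct cities at distance zero. We write $\mathrm{TOUR}(d)$ for the length of a shortest tour, and $\mathrm{OPT}(d)$ for the optimum of the problem under discussion (tour or path). For a set $Y$ of cities, $\mathrm{mst}(Y)$ is the length of a minimum spanning tree on $Y$. The norm $\|\cdot\|$ of a matrix is the Frobenius norm, and $x^+=\max(x,0)$.

If $f\geq 0$ is 1-Lipschitz with respect to $d$, then
$$d[f](u,v)=\min\{d(u,v),\,f(u)+f(v)\}$$
is a metric. If $d/F$ is obtained by contracting the edges of a forest $F$, then
$$\mathrm{OPT}(d)\le \mathrm{OPT}(d/F)+2d(F).\tag{1}$$
To see this, add $F$ to a solution for $d/F$ and correct the parities within $F$.

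An *ordering* $\pi$ places the cities at positions $0,\dots,n-1$. For tours we set $\pi(n)=\pi(0)$. For paths we allow only orderings with the prescribed first and last city, and set $\pi(n)=\pi(n-1)$. The *edges* of $\pi$ are $e_i=(\pi(i),\pi(i+1))$ for $0\le i<n$. The position of city $v$ is $\mathrm{pos}(v)$.

### 2.2 SDP Relaxations

An *SDP relaxation of size $r$* consists of an affine slice of the cone of $r\times r$ positive semidefinite (psd) matrices, a point $Z_T$ of the slice for each tour $T$, and an affine objective for each metric $d$ that takes the value $d(T)$ at $Z_T$. Linear inequalities count as diagonal entries. All the SDPs in [12] have this form, and the subtour LP has such a formulation of polynomial size [25].

**Lemma 2.1.** *Suppose an SDP relaxation of size $r$ has gap at most $\rho$ on a family of metrics. Then there are psd matrices $G_T$ and $F_d$, of a common order at most $r+1$, such that for all tours $T$ and all $d$ in the family,*
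$$d(T)-\mathrm{TOUR}(d)/\rho=\operatorname{tr}(F_dG_T),\qquad \operatorname{tr}G_T\le1,\qquad \operatorname{tr}F_d\le (r+1)\max_T d(T).$$

*Proof.* The factorization is the standard consequence of SDP duality [6]. For the trace bounds (compare [7]), restrict to the span of the ranges of the $G_T$, say of dimension $r'$. Change basis so that a matrix of maximum determinant in their convex hull is the identity. Optimality gives $\operatorname{tr}G_T\le r'$. Since the identity is a convex combination of the $G_T$, we have $\operatorname{tr}F_d\le\max_Td(T)$. Now divide each $G_T$ by $r'$ and multiply each $F_d$ by $r'$. ∎

The *degree* of a real function of $\pi$ is its least degree as a polynomial in the indicators $\mathbf 1[\pi(i)=v]$. A *pseudo-expectation of level $k$* is a linear functional $\tilde{\mathbb E}$ on the functions of degree at most $2k$ such that $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}f^2\ge0$ whenever $\deg f\le k$. The relaxation $\mathrm{Las}_k$ minimizes
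$$C(d)=\sum_i\tilde{\mathbb E}\,d(e_i)$$
over all such functionals. It is exact for $k\geq n$. It can be written down in time $n^{O(k)}$, because the linear dependencies among monomials form the kernel of their Gram matrix under a uniformly random ordering.

A function $Z$ of $\pi$, with values in any set, has *complexity at most $q$* if every indicator $\mathbf 1[Z=z]$ has degree at most $q$. Thus $\pi(i)$ and $\mathrm{pos}(v)$ have complexity at most 1. We use two rules.

- Anything computed by $j$ adaptive queries to functions of complexity at most $q$ has complexity at most $jq$.
- If any number of events of complexity at most $q$ are mutually exclusive, then the variable recording which one occurs, if any, has complexity at most $q$.

If the complexity of $Z$ is at most the level, the numbers $\tilde{\mathbb E}\mathbf 1[Z=z]=\tilde{\mathbb E}\mathbf 1[Z=z]^2$ form a true probability distribution. So $\tilde{\mathbb E}$ respects every pointwise inequality between functions of $Z$, and every sum of such inequalities.

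**Lemma 2.2.** *Let $Z$ have complexity at most $q$. Suppose $Z$ determines a metric $g$, positions $a\le b$, and the city $\pi(a)$. At level $q+2$,*
$$\tilde{\mathbb E}\,g(\pi(a),\pi(b))\le\sum_i\tilde{\mathbb E}\,\mathbf 1[a\le i<b]\,g(e_i).$$

*Proof.* The difference between the two sides is the sum over $i$ of the pseudo-expectations of
$$\mathbf 1[a\le i<b]\big(g(\pi(a),\pi(i))+g(e_i)-g(\pi(a),\pi(i+1))\big).$$
Each of these is a nonnegative function of $(Z,\pi(i),\pi(i+1))$. ∎

This already answers the first question of [12].

**Proposition 2.3.** *For tours, the value of $\mathrm{Las}_4$ is at least that of the subtour LP.*

*Proof.* The vector $x_{uv}=\sum_i\tilde{\mathbb E}\mathbf 1[e_i=\{u,v\}]$ is nonnegative and satisfies the degree constraints. Given a cut, pick cities $u,v$ on opposite sides. Apply Lemma 2.2, with the cut metric, to both arcs of the tour between $\mathrm{pos}(u)$ and $\mathrm{pos}(v)$; the proof is the same for the arc that wraps around. Each arc contributes at least 1 to the cut. ∎

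## 3 Instances with a Depot

Let $d$ be a metric on $V\cup\{o\}$, where $o$ is a *depot*. A *loop* is a possibly empty sequence $P$ of distinct cities of $V$. Its length $d(P)$ is that of the closed walk $o,P,o$.

**Theorem 3.1.** *Let $n$ be sufficiently large. Suppose an SDP relaxation of size $r\le2^{n^8}$ on $n^{40}$ cities has gap at most $\rho$ on the instances obtained from $d$ by copying $o$ and relabeling. Let $z_1,\dots,z_n$ be loop-valued functions of $\pi$, each of complexity at most $q$, that partition $V$ for every $\pi$. Put $k=\lceil\log_n r\rceil+3$. Then every pseudo-expectation of level $2kq$ satisfies*
$$\sum_i\tilde{\mathbb E}\,d(z_i)\ \ge\ \Big(\frac1\rho-\frac3{n^2}\Big)\mathrm{TOUR}(d).$$

We will hide the loops among many dummy loops. The next lemma says that a small psd factor then has a square root that is nearly of low degree in the hidden loops.

Let $\Omega$ be a finite set, and view $y\in(\Omega^N)^m$ as $m$ groups of $N$ *rows*. To *plant* $w\in\Omega^m$, draw $y$ uniformly and, for each $i$, overwrite a uniformly random row of group $i$ with $w_i$.

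**Lemma 3.2.** *Let $\lambda\ge1$ and $N\ge\lambda m\kappa$, where*
$$\kappa=1+\ln r+m\ln\big((1+2\lambda)(1+|\Omega|)\big).$$
*Let $G(y)$ be $r\times r$ psd matrices of trace at most 1, and let $\bar G(w)$ be the mean of $G(y)$ when $w$ is planted. Then there are matrices $H_\alpha(w)$ for $\alpha\subseteq[m]$, where $H_\alpha$ depends only on $w_\alpha=(w_i)_{i\in\alpha}$, such that $H=\sum_\alpha H_\alpha$ satisfies*
$$H(w)^TH(w)=\bar G(w)\qquad\text{and}\qquad\sum_\alpha\lambda^{|\alpha|}\,\mathbb E_w\|H_\alpha(w)\|^2\le3 .$$

*Proof.* We plant one group at a time. After $i$ steps we have, for each value of the remaining groups, matrices $H_\alpha(w_\alpha)$ for $\alpha\subseteq[i]$. Their sum $H$ is such that $H^TH$ is the mean of $G$ when $w_1,\dots,w_i$ are planted. Initially $H_\emptyset=G^{1/2}$.

Place the blocks $(\lambda/|\Omega|)^{|\alpha|/2}H_\alpha(w_\alpha)$ side by side, for all $\alpha$ and all $w_\alpha$, to form a matrix $W$. It has $r(1+|\Omega|)^i$ columns, and
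$$\|W\|^2=\sum_\alpha\lambda^{|\alpha|}\,\mathbb E_w\|H_\alpha\|^2.$$
Moreover, $H=WE(w_1,\dots,w_i)$ for a fixed matrix $E$ that selects and rescales blocks.

Let $\Gamma=W^TW$. Let $\Gamma_u$ be its mean when $u\in\Omega$ is planted in group $i+1$, and let $\bar\Gamma=\mathbb E_u\Gamma_u$. Read the new $H_\alpha$ from the blocks of $\bar\Gamma^{1/2}$, and read $H_{\alpha\cup\{i+1\}}(w_\alpha,u)$ from the blocks of $\Gamma_u^{1/2}-\bar\Gamma^{1/2}$. In both cases, undo the scaling $(\lambda/|\Omega|)^{|\alpha|/2}$. The new sum is $\Gamma_u^{1/2}E$. Its Gram matrix is $E^T\Gamma_uE$, which is the required mean of $G$.

The new value of $\|W\|^2$ is
$$\operatorname{tr}\bar\Gamma+\lambda\,\mathbb E_u\|\Gamma_u^{1/2}-\bar\Gamma^{1/2}\|^2 .$$
This is at most $(1+2\lambda)\operatorname{tr}\bar\Gamma$, so $\|W\|^2\le(1+2\lambda)^m$ throughout. Lemma A.1 in the appendix therefore bounds the second term by $\frac\lambda N\big((\kappa-1)\operatorname{tr}\bar\Gamma+1\big)$.

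Let $\tau$ be the mean of $\|W\|^2$ over the remaining groups. In each step, $\max(\tau,1)$ grows by a factor of at most $1+\lambda\kappa/N\le1+1/m$. It starts at 1, so it ends below 3. ∎

*Proof (of Theorem 3.1).* Scale so that $\mathrm{TOUR}(d)=1$; the case $\mathrm{TOUR}(d)=0$ is trivial. All distances are then at most $1/2$. Set
$$M=n^{40},\quad N=n^{17},\quad m=2n,\quad\lambda=(2n+1)^7,\quad\Omega=[M]^{n+1}.$$

For an injective map $U:V\to[M]$, let $d_U$ be the metric on $[M]$ that puts city $U(v)$ at $v$ and every other city at $o$. Its optimum is 1, and every tour has length at most $n$. Let $F(U)$ be its factor from Lemma 2.1, so that $\operatorname{tr}F(U)\le2nr$. Put $F(U)=0$ if $U$ is not injective.

If all entries of $y\in(\Omega^N)^m$ are distinct, let $G(y)$ be the factor of the tour that lists those entries in order and then the remaining cities. Otherwise put $G(y)=0$. A uniform $y$ has at most $4n^{19}$ entries, so they are distinct with some probability $p\ge1/2$. Since $\lambda m\kappa=O(n^{16})$, Lemma 3.2 applies to $G$.

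*Planting a solution.* A *packing* is an $n$-tuple $z$ of pairwise disjoint loops. Complete it to a partition $\bar z$ of $V$ into $2n$ loops by adding one loop for each $v\in V$. This loop is $(v)$ if $z$ misses $v$, and is empty otherwise.

Draw $U:V\to[M]$ and $\xi\in\Omega^m$ uniformly. Let $w_i$ consist of the $U$-labels of the cities of $\bar z_i$, padded to length $n+1$ with entries of $\xi_i$. For each fixed packing, $w$ is uniform. Hence so is the array $y$ obtained by planting $w$.

If the entries of $y$ are distinct, then $U$ is injective. Each planted loop is then preceded and followed by cities at $o$, so the tour has $d_U$-length $\sum_id(\bar z_i)$. Therefore
$$p\Big(\sum_id(\bar z_i)-\frac1\rho\Big)=\mathbb E_{U,\xi}\operatorname{tr}\big(F(U)\bar G(w)\big)=\mathbb E_{U,\xi}\|H(w)F(U)^{1/2}\|^2.\tag{2}$$

Let $H_\le=\sum_{|\alpha|\le k}H_\alpha$. By Lemma 3.2 and Cauchy–Schwarz,
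$$\mathbb E\|H-H_\le\|^2\le3\sum_{j>k}(2n/\lambda)^j\le4(2n+1)^{-6k}.$$
Also $\mathbb E\|H\|^2\le1$. So for every packing, replacing $H$ by $H_\le$ changes the right side of (2) by at most $12nr(2n+1)^{-3k}$.

*Applying the pseudo-expectation.* For $J\subseteq[n]$, let $z_J$ be $z(\pi)$ with the loops outside $J$ emptied. For a function $h$ on packings, define
$$\Phi(h)=\sum_{|J|\le2k}\ \sum_{J'\subseteq J}(-1)^{|J\setminus J'|}\,\tilde{\mathbb E}\,h(z_{J'}).$$
Each $z_{J'}$ has a true distribution, so $|\Phi(h)|\le(2n+1)^{2k}\max|h|$. By inclusion–exclusion, $\Phi(h)=\tilde{\mathbb E}h(z(\pi))$ whenever $h$ depends on at most $2k$ loops. By linearity, the same holds for sums of such functions.

On packings, the loop added for $v$ is determined by the 0/1 quantity $\sum_i\mathbf 1[v\in z_i]$, and any function of that loop is affine in this quantity. So for fixed $U$ and $\xi$, each entry of $H_\le(w)F(U)^{1/2}$ is a sum of functions of at most $k$ loops. As a function of $\pi$ it has degree at most $kq$. Hence $\Phi$ is nonnegative on its square.

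The left side of (2) is a sum of functions of single loops, and $z(\pi)$ misses no city. Applying $\Phi$ to (2) thus gives
$$p\Big(\sum_i\tilde{\mathbb E}\,d(z_i)-\frac1\rho\Big)\ge-12nr(2n+1)^{-k}\ge-\frac{3}{2n^2}.$$
Dividing by $p\ge1/2$ completes the proof. ∎

Call an instance *$D$-centered* if some city $o$ satisfies $\sum_vd(o,v)\le D\cdot\mathrm{TOUR}(d)$. This includes every instance with distances in $[1,D]$. For fixed $D$, constant levels of the hierarchy are optimal on this class among all polynomial-size SDPs.

**Corollary 3.3.** *Suppose an SDP relaxation of size $r$ on $n^{40}$ cities has gap at most $\rho$ on $D$-centered instances. For large $n$, level $O\big((1+D/\epsilon)(1+\log_nr)\big)$ has value at least $(1/\rho-\epsilon)\mathrm{TOUR}(d)$ on every $D$-centered instance with $n$ cities.*

*Proof.* Let $K=\lceil4D/\epsilon\rceil$. If $K\ge n$ or $r>2^{n^8}$, the level is large enough to be exact. Otherwise, choose positions around the cycle with spacings between $K$ and $2K$, and rotate them at random. Make a detour to a copy of $o$ just before each chosen position.

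This gives loops of complexity at most $2K$. The expected extra length is at most $\frac2K\sum_vd(o,v)\le\frac\epsilon2\mathrm{TOUR}(d)$. Copying $o$ preserves the class, so Theorem 3.1 applies to the best rotation. ∎

## 4 All Metric Instances

A general metric has no depot nearby, and it may have structure at many scales. Moreover, a pseudo-expectation cannot simply be restricted to a subset of the cities, because "the next city of the subset" has high complexity. This section overcomes both difficulties.

Fix $\epsilon\le1/5$, let $n$ be large, and put
$$L=\lceil\log_2n\rceil,\qquad\Lambda=6L^{3/\epsilon},\qquad Q=\lceil\Lambda L^4\rceil.$$
A variable is *local* if its complexity is $Q^{O(1)}$, with an absolute constant in the exponent. Fix a pseudo-expectation whose level is a sufficiently large power of $Q$. Probabilities of local events refer to it. A quantity is *negligible* if it is $O(L^{-2})$; in particular, $O(1/Q)$ is negligible.

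A metric $d$ is *bounded* if its nonzero distances are at least $n^{-2}$ and $\mathrm{TOUR}(d),C(d)\le4$. It is *thin below $R$* if $\mathrm{mst}(Y)\le Q\operatorname{diam}(Y)$ for every $Y\subseteq V$ of diameter less than $R$.

### 4.1 Routing Inside Atoms

We use the standard low-diameter decomposition [3]. Given edge weights $x\ge0$ and $\Delta>0$, the set $V$ can be partitioned into sets of diameter at most $\Delta$ so that the separated edges have total weight $O(L\sum_ex_ed(e)/\Delta)$. We apply it with $x_e$ equal to the pseudo-expected number of uses of $e$.

For a bounded metric and $\Delta\le4$, taking common refinements gives nested partitions $\mathcal A_0,\dots,\mathcal A_h$ into *clusters*, with $1\le h=O(L)$, such that:

- clusters of $\mathcal A_i$ have diameter at most $2^{-i}\Delta$, and clusters of $\mathcal A_h$ have diameter zero;
- the pseudo-expected number $X_i$ of edges separated by $\mathcal A_i$ is $O(L2^i/\Delta)$.

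The clusters of $\mathcal A_0$ are called *atoms*. We may assume that each atom contains a *center*, and that the centers are at least $\Delta/4$ apart. To arrange this, start from parts of diameter $\Delta/4$ and pick one city in each. Take a maximal $\Delta/4$-separated set of these cities as centers, and merge each part into that of the center nearest to its picked city. There are then $O(1/\Delta)$ atoms.

We will choose a set $S_A$ of *samples* in each atom $A$. A *gap* of $A$ is the interval between the positions of two samples of $A$ that are consecutive in $\pi$. An *ownership rule* is a local rule that declares some gaps of $A$ *owned*, and names in each other gap of $A$ a position whose city is outside $A$. For $w\in S_A$, let $w^+$ be the other end of the owned gap that begins at $w$. If there is no such gap, let $w^+=w$.

**Lemma 4.1.** *Let $d$ be bounded and thin below $2\Delta$. There are nonempty sets $S_A\subseteq A$, of size at most $Q^2+1$, with the following property. Take any ownership rules, and any metrics $d_A$ on $V$ that agree with $d$ on $A$. Then each sample $w$ has a local* block*, which is a sequence of cities beginning with $w$. The blocks always partition $V$, and*
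$$\sum_w\tilde{\mathbb E}\,\mathrm{len}(w)\le\sum_A\sum_i\tilde{\mathbb E}\,\mathbf 1[e_i\text{ is in an owned gap of }A]\,d_A(e_i)+O(L^{-2}),$$
*where $\mathrm{len}(w)$ is the length of the path that runs through the block of $w$ and on to $w^+$.*

*Proof.* Root a minimum spanning tree of each atom. Let $\omega(v)$ be the length of the edge from $v$ to its parent, with $\omega=0$ at the root. Then $\omega(V)=O(Q)$ by thinness.

For a cluster $B\in\mathcal A_i$, let $v_B$ be a city of $B$ of least depth. Replacing the parent edges of $B\setminus\{v_B\}$ by a spanning tree of $B$ keeps the atom connected. Hence
$$\omega(B\setminus\{v_B\})\le\mathrm{mst}(B)\le Q2^{-i}\Delta.$$
Let $S_B$ consist of $v_B$ and $Q^2$ independent draws from $B\setminus\{v_B\}$ with probabilities proportional to $\omega$. If this set has weight zero, make no draws.

Say that $v\in B$ *sees* an edge if no city of $S_B$ lies between $v$ and the nearer end of that edge, inclusive. Say that $v$ is *extreme* if it comes strictly before, or strictly after, all of $S_B$. For $i<h$, define
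$$\mathrm{risk}_i(v)=\mathbf 1[v\text{ is extreme}]+\#\{\text{edges seen by }v\text{ that meet }B\text{ and are separated by }\mathcal A_{i+1}\}.$$
Among any $Q^2+1$ draws, at most two see a given edge relative to the other draws, and at most two are extreme. These are inequalities between local variables. By exchangeability, the mean of $\sum_v\omega(v)\,\tilde{\mathbb E}\,\mathrm{risk}_i(v)$ over the draws is at most
$$\frac2{Q^2}\Big(\omega(V)+Q2^{-i}\Delta\cdot2X_{i+1}\Big)=O(L/Q).$$
Fix all the sets $S_B$ so that the sum over $i$ is $O(L^2/Q)$, which is negligible.

*The routing.* The *record* of an atom consists of the positions of its samples and the output of its ownership rule. The record of any other cluster $B$ consists of its parent's record and the positions of $S_B$. All records are local.

Given the record of an atom, hand the atom its owned gaps and proceed from the top down.

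1. A cluster other than an atom draws its record from the conditional distribution given its parent's record.
2. The cluster $B$ subdivides the intervals it holds at the positions of $S_B$.
3. Each interval whose two end cities lie in the same child is handed to that child. Every other interval is replaced by a single edge between its end cities.

Clusters of $\mathcal A_h$ replace all their intervals by edges. In the end, each owned gap has become a walk from $w$ to $w^+$ inside $A$.

The record of each cluster has the same distribution in this process as under $\tilde{\mathbb E}$. If the records are instead read from a true ordering, the replaced intervals tile the owned gaps. Apply Lemma 2.2, with the metric $d_A$, to each replaced interval. It follows that the expected length of the walks is at most the double sum in the statement.

*Missed cities.* Call $v$ *missed* if its cluster in $\mathcal A_h$ contains neither a city on these walks nor a sample of its atom. This event depends only on the records of the clusters containing $v$. So we may evaluate its probability under $\tilde{\mathbb E}$, jointly with $\mathrm{pos}(v)$.

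Suppose $v$ is missed, and let $B\in\mathcal A_i$ be the first cluster containing $v$ that does not hand $\mathrm{pos}(v)$ down to the child containing $v$. Then $v\notin S_B$. Either $v$ is extreme, or the record names a position $p$ whose city is outside that child, with no city of $S_B$ strictly between $\mathrm{pos}(v)$ and $p$. Here $p$ is an end of the replaced interval, or the position named in a gap that is not owned.

Apply Lemma 2.2 between $\mathrm{pos}(v)$ and $p$, with the cut metric of that child. It shows that $v$ is missed with probability at most $\sum_i\tilde{\mathbb E}\,\mathrm{risk}_i(v)$.

Attach each missed city by its doubled parent edge. The roots are samples, so this connects every missed city, at negligible expected cost. Attach the remaining cities at zero cost, and shortcut the walks to obtain blocks. Finally, fix the best outcome of the process for each value of the atom's record. For values of probability zero, choose arbitrary valid blocks. The blocks are now functions of the atom's record, so they are local. ∎

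### 4.2 From a Pseudo-Expectation to Loops

**Proposition 4.2.** *Let $d$ be a bounded metric on $V\cup\{o\}$ that is thin below $R$. Suppose every city is within distance $t$ of $o$, where $R\le t\le\min(\Lambda R,L^{-2})$. Then there are a metric $\hat d\le d$ and local loops $z_1,\dots,z_n$ that always partition $V$, such that*
$$\mathrm{TOUR}(d)\le\mathrm{TOUR}(\hat d)+O(L^{-2})\qquad\text{and}\qquad\sum_i\tilde{\mathbb E}\,\hat d(z_i)\le C(d)+O(L^{-2}).$$

We prove this in the rest of the subsection. The idea is to follow the tour from one sample to the next by binary search on positions. Such a search can overlook an excursion that leaves an atom and returns to it. Excursions that are likely to be overlooked are checked explicitly. The others become separate loops through randomly opened hubs.

Take atoms at scale $\Delta=R/L^4$, with the samples from Lemma 4.1, and let $S$ be the set of all samples. Since $t\le Q\Delta$,
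$$t\cdot\#\{\text{atoms}\}=O(Q),\qquad t|S|=O(Q^3),\qquad tX_0=O(QL).\tag{3}$$
Halve $[0,n]$ repeatedly to get a binary tree of intervals, of height at most $L$, whose leaves are the intervals $[i,i+1]$. An interval $[a,b]$ *contains* the edge $e_i$, and the city at position $i$, when $a\le i<b$.

**Lists and hubs.** An atom $A$ *flanks* a sample $w$ if some tree interval $[a,b]$ containing $w$ has $\pi(a)\in A$. Call $w$ *likely* for $A$ if this happens with probability at least $Q^{-6}$. At most $L+1$ atoms flank $w$ at once, so $w$ is likely for at most $Q^7$ atoms. An atom is *crowded* if more than $Q^{11}$ samples are likely for it.

Let $\mathrm{List}(A)$ contain all samples within distance $L^3\Delta$ of $A$. If $A$ is not crowded, also include the samples that are likely for $A$. The centers of the atoms within distance $L^3\Delta$ of $A$ are $\Delta/4$-separated and have diameter less than $R$. By thinness there are $O(QL^3)$ of them. So every list has size $O(Q^{11})$.

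Make the center of each crowded atom a *hub*. Make each other center a hub independently with probability $Q^{-2}$. Let $\psi(v)$ be the distance from $v$ to the nearest hub or to $o$, whichever is smaller, and put $\hat d=d[\psi]$. Note that $\psi\le t$.

A sample $w$ is *unlucky* if it is flanked by an atom $A$ with $w\notin\mathrm{List}(A)$ whose center is at distance less than $\psi(w)$ from $w$. Such an atom is not crowded, so it flanks $w$ with probability less than $Q^{-6}$. On average over the hubs, at most $Q^2$ centers are closer to $w$ than $\psi(w)$. So $w$ is unlucky with average probability at most $Q^{-4}$. There are also at most $Q^{-4}|S|$ crowded atoms. By (3), we can fix the hubs so that
$$t\big(\#\{\text{hubs}\}+\tilde{\mathbb E}\,\#\{\text{unlucky samples}\}\big)=O(1/Q).\tag{4}$$
The metric $\hat d$ contracts the star joining $o$ to the hubs. So (1) gives the first inequality of the proposition.

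**Segments.** A tree interval $[a,b]$ is *closed* if $\pi(a)$ and $\pi(b)$ lie in the same atom $A$, called its *anchor*, and it contains no sample of $\mathrm{List}(A)$. Otherwise it is *open*. This is a local event.

The *home* of a sample or an edge is the smallest closed interval containing it. The home of a closed interval is the smallest closed interval properly containing it. If there is none, the home is $*$, an extra copy of $[0,n]$ placed above the root.

The *pieces* of a home $I$ are the closed intervals with home $I$, together with the open leaves whose edge has home $I$. If $I$ is the home of some sample, its pieces tile it. The leaf containing a sample is open, since the sample is on the list of its own atom. So each sample with home $I$ sits at a boundary between pieces.

Cut each such $I$ at the positions of the samples whose home is $I$. We call the resulting intervals *segments*. Each sample begins one segment and ends one, and distinct segments have no piece in common.

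Put $K=Q^5$. A segment is *short* if it has at most $K$ pieces, and *long* otherwise. A *link* is a short segment with a sample at each end. The piece that begins at a given boundary is the largest closed interval properly inside $I$ that begins there, or else the leaf. The same holds for the piece that ends there. Hence we can determine locally whether a segment at a given sample is short and, if it is, find its pieces.

We now define ownership. For a gap of $A$ from $w$ to $w'$, *inspect* the positions of $\mathrm{List}(A)$ and the ends of all tree intervals that contain $w$ or $w'$. The gap is owned if every inspected position in the gap holds a city of $A$. This is an ownership rule.

**Claim 4.3.** *An owned gap of $A$ is a link, and all its closed pieces have anchor $A$.*

*Proof.* A tree interval containing exactly one of $w,w'$ has an end in the gap, and that end holds a city of $A$. The interval also contains a sample of $\mathrm{List}(A)$, so it is open. Thus $w$ and $w'$ have the same home.

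Apart from the leaf of $w$, the gap is tiled by at most $2L$ maximal tree intervals that contain only positions strictly between $w$ and $w'$. Each is the sibling of an interval containing $w$ or $w'$, so both its ends are inspected and lie in $A$. None contains a listed sample, since that would be a sample of $A$ inside the gap. These intervals are therefore closed with anchor $A$, and they are pieces of the common home. ∎

**The loops.** The links arrange the samples into disjoint paths, which we cut into short parts. Mark each sample independently with probability $Q^{-4}$. A sample is a *head* if it starts a path. It is also a head, called an *extra* head, if it is marked or if it has $K$ immediate predecessors on its path and all of them are unmarked.

For a head $w$, let $z_w$ be the concatenation of the blocks along its path, from $w$ up to but excluding the next head. Let $z_v$ be empty for all other cities $v$. Each loop has at most $K+1$ blocks, so it is local. The loops partition $V$. Each sample is an extra head with average probability at most $Q^{-4}+e^{-Q}$. By (3), we can fix the marks so that $t\,\tilde{\mathbb E}\,\#\{\text{extra heads}\}$ is negligible.

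Give each segment a *price*:

- an owned link has price zero;
- any other link, from $w$ to $w'$, has price $\hat d(w,w')$;
- a segment that is not a link has price $\psi(w)$ for each sample $w$ at an end of it.

Every price is at most $2t$. Apply the triangle inequality to each loop separately. Since each sample lies in exactly one loop,
$$\sum_v\tilde{\mathbb E}\,\hat d(z_v)\le\sum_w\tilde{\mathbb E}\,\mathrm{len}(w)+\tilde{\mathbb E}[\text{total price}]+O(L^{-2}).\tag{5}$$

**Claim 4.4.** *The following segments have negligible total price: long segments, segments with an unlucky sample at an end, and the first and last segments of $*$.*

*Proof.* The second kind is handled by (4), and the third kind has price $O(t)$.

An open interval either contains a sample or has its ends in different atoms. By Lemma 2.2, the pseudo-expected number of open intervals is at most $(L+1)(|S|+X_0)$.

For a sample at an end of a long segment, consider the $K$ pieces of that segment nearest to it. At least $K-2$ of them have an open parent. Each tree interval arises in this way at most once from each direction, so the corresponding local events are mutually exclusive. By (3), the total price of long segments is $O\big(tL(|S|+X_0)/K\big)=O(1/Q)$. ∎

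**Paying for the remaining segments.** Segments can be nested, so we must avoid charging an edge twice. For a metric $g\le d$ and an atom $A$, put $\phi=g(\cdot,A)$ and define
$$\mathrm{near}(g,A)=g[(\Delta-\phi)^+],\qquad\mathrm{far}(g,A)=g[(\phi-\Delta)^+].$$
The metric $\mathrm{near}(g,A)$ agrees with $g$ on $A$. Also,
$$\mathrm{near}(g,A)+\mathrm{far}(g,A)\le g.$$
Indeed, one of the two terms vanishes on $(u,v)$ unless $\Delta$ lies between $\phi(u)$ and $\phi(v)$, and then their sum is at most $|\phi(u)-\phi(v)|$.

Put $d_*=d$. For a closed interval $J$ with anchor $A$ and home $I$, define recursively
$$\nu_J=\mathrm{near}(d_I,A),\qquad d_J=\mathrm{far}(d_I,A).$$
These metrics are local. For each edge $e$, with home $I(e)$, telescoping gives the local inequality
$$d_{I(e)}(e)+\sum_{J\ni e,\ J\text{ closed}}\nu_J(e)\le d(e).\tag{6}$$

Let the *budget* of a closed piece $J$ be $\sum_{e\in J}\nu_J(e)$. Let the budget of an open leaf with edge $e$ be $d_{I(e)}(e)$. For each tree interval, the events that it is a piece of one or another short segment are mutually exclusive. So by (6), the pieces of all short segments have total pseudo-expected budget at most $C(d)$.

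**Claim 4.5.** *Let $w$ be a sample whose home $I$ is not $*$. Let $O$ be the union of the anchors of the closed intervals containing $w$, and put $f=(d(\cdot,O)-(L+1)\Delta)^+$. Then $d_I\ge d[f]$ and $d(w,O)>L^3\Delta$. Unless $w$ is unlucky, $\psi(w)\le(1+O(L^{-2}))f(w)$.*

*Proof.* Let $O_j$ be the union of the first $j$ anchors from the top, and put $f_j=(d(\cdot,O_j)-j\Delta)^+$, with $f_0=\infty$. Suppose the metric $g$ reached after $j$ steps satisfies $g\ge d[f_j]$. For the next anchor $A$ we have $g(u,A)\ge\min\{d(u,A),f_j(u)\}$. Hence $(g(u,A)-\Delta)^+\ge f_{j+1}(u)$, and so $\mathrm{far}(g,A)\ge d[f_{j+1}]$. There are at most $L+1$ steps, which proves $d_I\ge d[f]$.

Each of these anchors flanks $w$ and does not have $w$ on its list. This gives $d(w,O)>L^3\Delta$. If $w$ is not unlucky, it also gives $\psi(w)\le d(w,O)+\Delta$, and the last assertion follows. ∎

*Proof (of Proposition 4.2).* First consider a segment $[a,b]$ with home $I$ that is neither owned nor covered by Claim 4.4. We claim that its price is at most
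$$(1+O(L^{-2}))\,d_I(\pi(a),\pi(b)).$$
If $I=*$, the segment is a link and the claim follows from $\hat d\le d$. For other links it follows from Claim 4.5, since $\hat d=d[\psi]$. Otherwise the segment joins a sample $w$ to an end of $I$. That end holds a city of $O$, so its $d_I$-distance from $w$ is at least $f(w)$, and Claim 4.5 again applies.

Next, $d_I(\pi(a),\pi(b))$ is at most the sum, over the pieces of the segment, of the $d_I$-distance between the two ends of the piece. For an open leaf, this distance is its budget. For a closed piece $J$, it equals the $\nu_J$-distance, since both ends lie in the anchor. By Lemma 2.2, this is at most the budget of $J$ in pseudo-expectation.

Now consider owned links. Apply Lemma 4.1 with $d_A=\mathrm{near}(d,A)$. Let an owned link of $A$ have home $I$. We claim that $d_A\le d_I$. This is clear if $I=*$. Otherwise, Claim 4.5 shows that $f\ge2\Delta$ on all cities within distance $\Delta$ of $A$. The metric $d_A$ is at most $\min(d,2\Delta)$, and it vanishes on pairs with neither city within distance $\Delta$ of $A$. Hence $d_A\le d[f]\le d_I$.

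Since also $d_I(\cdot,A)\le d(\cdot,A)$, we obtain $d_A\le\mathrm{near}(d_I,A)$. By Claim 4.3, the $d_A$-length of the owned link is therefore at most the budget of its pieces.

Thus the right side of (5) is at most $1+O(L^{-2})$ times the total budget, plus a negligible term. This is $C(d)+O(L^{-2})$. ∎

### 4.3 Separating the Scales

**Lemma 4.6.** *Let $d$ be bounded, with $\mathrm{TOUR}(d),C(d)\le2$. Suppose $d$ is thin below $R\ge n^{-2}$ but not below $2R$. Then there are a bounded metric $d'$ on $V$ that is thin below $2R$, and a metric $d''$ satisfying the hypotheses of Proposition 4.2, such that $\mathrm{TOUR}(d')\le\mathrm{TOUR}(d)$ and*
$$\mathrm{OPT}(d)\le\mathrm{OPT}(d')+\mathrm{TOUR}(d'')+O(L^{-2}),\tag{7}$$
$$C(d')+(1-2\epsilon)\,C(d'')\le C(d)+O(L^{-2}).\tag{8}$$

*Proof.* Call $Y$ *fat* if $\operatorname{diam}Y<2R$ and $\mathrm{mst}(Y)>Q\operatorname{diam}Y$. A fat set has diameter at least $R$, so $\mathrm{mst}(Y)>QR$. Take a maximal family of fat sets at pairwise distance at least $2R$. Say it has $m$ members, and choose a *pole* in each.

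Shortcut an optimal tour to the union of these sets. The edge leaving each maximal run inside one set is longer than that set's diameter. So the tour pays for spanning trees of all $m$ sets. This gives $mQR\le2$, and hence $m\Lambda R\le2L^{-4}$.

Let $\phi(v)$ be the distance from $v$ to the nearest pole. By maximality, $\phi<6R$ on every fat set. Let $b(t)$ be the pseudo-expected number of edges with exactly one end in $\{\phi\le t\}$. Put $\mathrm{vol}(t)=\int_0^tb$, which is at most $C(d)\le2$. Some $t\in[6R,\Lambda R]$ satisfies
$$t\,b(t)\le\epsilon\big(\mathrm{vol}(t)+L^{-2}\big).\tag{9}$$
Otherwise $\mathrm{vol}+L^{-2}$ would grow over this range by a factor of at least $(\Lambda/6)^\epsilon=L^3$, which is impossible. Fix such a $t$, and let $W=\{\phi\le t\}$.

Join two poles if they are within distance $L^2t$, and call the resulting components *classes*. They have a spanning forest $F$ of length at most $mL^2t\le2L^{-2}$. Define two metrics.

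- To get $d'$, move each city of $W$ to its nearest pole and contract $F$.
- To get $d''$, use $\min(d,2t)$ on $W$, add a depot $o$ at distance $t$ from all of $W$, and put the cities outside $W$ at $o$.

Clearly $\mathrm{TOUR}(d')\le\mathrm{TOUR}(d)$ and $\mathrm{TOUR}(d'')\le\mathrm{TOUR}(d)+2t$. A set whose $d'$-diameter lies in $(0,2R)$ avoids $W$ and keeps its original distances. It is therefore not fat, so $d'$ is thin below $2R$. Similarly, $d''$ is thin below $R$.

For (7), break an optimal $d''$-tour at its visits to the depot location and at its edges of length $2t$. This yields paths that cover $W$, and the tour pays $2t$ for each path beyond its $d$-length. Consecutive cities on a path have their nearest poles in the same class. So in $d/F$, each path can be closed through its class at cost at most $2t$. Splice these closed walks into an optimal $d'$-solution, paying at most $2t$ more to restore prescribed ends. Then (1) gives (7).

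For (8), compare the metrics on each pair of cities.

- If both are outside $W$, or both are in $W$ and assigned to the same class, then $d'+d''\le d$.
- If they are assigned to different classes, then $d\ge(L^2-2)t$, so $d'+d''\le d+4t\le(1+O(L^{-2}))d$.
- If exactly one is in $W$, then $d'+d''\le d+2t$.

Thus $C(d')+C(d'')\le C(d)+2tb(t)+O(L^{-2})$. Moreover,
$$d''(u,v)\ge|\min(\phi(u),t)-\min(\phi(v),t)|,$$
so $\mathrm{vol}(t)\le C(d'')$. Now (9) gives (8), which also shows that $C(d'),C(d'')\le4$. ∎

We can now prove the main theorem.

*Proof (of Theorem 1.1).* We may assume $\rho\le2$, since otherwise we can use the subtour LP in place of the given SDP. We may also assume that $n$ is large and $r\le2^{n^8}$, since otherwise the level is at least $n$. Take an optimal pseudo-expectation of level $Q^{c'}\log r$, for a large absolute constant $c'$.

The case $\mathrm{TOUR}(d)=0$ is trivial. Otherwise scale so that $\mathrm{TOUR}(d)=1$. Then $\mathrm{OPT}(d)\ge1/2$ and $C(d)\le1$. Add $n^{-2}$ to all distances between distinct cities. This does not decrease $\mathrm{OPT}$, it increases $C$ by at most $1/n$, and it makes $d$ thin below $n^{-2}$.

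Let $R$ run through $n^{-2},2n^{-2},4n^{-2},\dots$ until it exceeds 8. Whenever the current metric is not thin below $2R$, apply Lemma 4.6 and continue with $d'$. There are $O(L)$ steps, so the hypothesis $C\le2$ persists. We obtain metrics $d_j''$ and a final metric $d^\circ$ that is thin at every scale, with
$$\mathrm{OPT}(d)\le\mathrm{OPT}(d^\circ)+\sum_j\mathrm{TOUR}(d_j'')+O(1/L),$$
$$C(d^\circ)+(1-2\epsilon)\sum_jC(d_j'')\le C(d)+O(1/L).$$

Proposition 4.2 and Theorem 3.1, applied to $\hat d$, give
$$\mathrm{TOUR}(d_j'')\le\rho\,C(d_j'')+O(L^{-2}).$$

For $d^\circ$, apply Lemma 4.1 with $\Delta=4$, the single atom $V$, and all gaps owned. Go from $\pi(0)$ to the first sample, through all the blocks, and from the last sample to $\pi(n)$. This walk is local, and it visits every city and has the required ends. Lemma 2.2 bounds its first and last steps. Hence
$$\mathrm{OPT}(d^\circ)\le C(d^\circ)+O(L^{-2}).$$

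Combining these bounds,
$$\mathrm{OPT}(d)\le\frac{\rho}{1-2\epsilon}\,C(d)+O(1/L).$$
Since $\mathrm{OPT}(d)\ge1/2$, the gap is $\rho+O(\epsilon)$ for large $n$. Rescaling $\epsilon$ completes the proof. ∎

**Corollary 4.7.** *The infimum of the integrality gaps of quasi-polynomial-size families of SDP relaxations of the metric TSP equals the infimum of the gaps of polylogarithmic levels of the hierarchy. Moreover, let $\beta,\epsilon>0$ be fixed. If level $\lceil n^\beta\rceil$ has gap greater than $\rho+\epsilon$ for infinitely many $n$, then every family of SDP relaxations with gap at most $\rho$ has size at least $2^{M^{\beta/41}}$ on $M$ cities, for infinitely many $M$.*

*Proof.* A polylogarithmic level has quasi-polynomial size. Everything else follows from Theorem 1.1 with $M=n^{40}$. ∎

**Corollary 4.8.** *There is an absolute constant $\epsilon_0>0$ such that a polylogarithmic level of the hierarchy has integrality gap at most $3/2-\epsilon_0$ for the metric path TSP.*

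*Proof.* The subtour LP has a polynomial-size formulation [25], and its gap for tours is at most $3/2-2\epsilon_0$ for some $\epsilon_0>0$ [13]. Apply Theorem 1.1 with $\epsilon=\epsilon_0$. ∎

## 5 Conclusions

Up to an arbitrarily small loss in the gap, the search for a good quasi-polynomial-size SDP relaxation of the metric TSP can be confined to one hierarchy. Its lowest levels correspond to the permutation-matrix relaxation with unbounded gap in [12]. Its fourth level dominates the subtour LP, and its polylogarithmic levels match every small SDP. Two questions remain.

**Question 5.1.** Is the optimal gap in Corollary 4.7 smaller than the gap of the subtour LP? Corollary 4.8 gives a positive answer for paths.

**Question 5.2.** Do constant levels match all polynomial-size SDPs on general metrics, as they do on the centered instances of Corollary 3.3?

## Appendix A: A Matrix Inequality

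**Lemma A.1.** *Let $y$ be uniform on $\Omega^N$, and let $\Gamma(y)$ be psd matrices of order $p$ with trace at most $b$, where $b\ge1$. Put $\bar\Gamma=\mathbb E\Gamma$ and $\Gamma_u=\frac1N\sum_j\mathbb E[\Gamma\mid y_j=u]$. Then*
$$\mathbb E_u\|\Gamma_u^{1/2}-\bar\Gamma^{1/2}\|^2\le\frac{\operatorname{tr}\bar\Gamma\cdot\ln(bp)+1}N.$$

*Proof.* For psd matrices with $\operatorname{range}A\subseteq\operatorname{range}B$, let
$$D(A\|B)=\operatorname{tr}(A\ln A-A\ln B-A+B).$$
This relative entropy is jointly convex in $(A,B)$ [21].

We have $D(A\|B)\ge\|A^{1/2}-B^{1/2}\|^2$. To see this, expand both sides in eigenbases of $A$ and $B$. The inequality reduces to $x\ln(x/x')-x+x'\ge(\sqrt x-\sqrt{x'})^2$ for scalars, which follows from $\ln\sqrt{x'/x}\le\sqrt{x'/x}-1$.

Let $\Gamma^{(j)}=\mathbb E[\Gamma\mid y_1,\dots,y_j]$. Using convexity twice and then telescoping,
$$N\,\mathbb E_uD(\Gamma_u\|\bar\Gamma)\le\sum_j\mathbb E\,D\big(\mathbb E[\Gamma\mid y_j]\,\big\|\,\bar\Gamma\big)\le\sum_j\mathbb E\,D\big(\Gamma^{(j)}\|\Gamma^{(j-1)}\big)=\mathbb E\operatorname{tr}(\Gamma\ln\Gamma)-\operatorname{tr}(\bar\Gamma\ln\bar\Gamma).$$
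Put $\tau=\operatorname{tr}\bar\Gamma$. Then $\mathbb E\operatorname{tr}(\Gamma\ln\Gamma)\le\tau\ln b$, and $-\operatorname{tr}(\bar\Gamma\ln\bar\Gamma)\le\tau\ln(p/\tau)\le\tau\ln p+1$. ∎
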